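\documentclass[12pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\e}{\mathrm{e}}
\DeclareMathOperator{\Card}{Card}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\bx}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\allowdisplaybreaks

\begin{document}
\title{Prime tuples and sign patterns in almost all Piatetski-Shapiro sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the prime $k$-tuples conjecture for the sequence $(\lfloor n^c\rfloor)_n$, for almost every $c>8/3$ and all $k$. In particular, such a sequence contains arbitrarily long strings of consecutive terms which are all prime, and these strings are counted by an asymptotic formula.
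In the whole range $c>1$ we prove Chowla's conjecture along $\lfloor n^c\rfloor$ in the mean over $c$. Hence, for almost every $c>1$, every sign pattern occurs in the Liouville function along $\lfloor n^c\rfloor$.
Both results come from an inequality which bounds correlations of any order along $\lfloor n^c\rfloor$, with polynomial losses, by Gowers norms on intervals of length $x^{1-1/c-\varepsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the multiplicative structure of blocks
\begin{equation}\label{block}
\floor{n^c},\ \floor{(n+1)^c},\ \ldots,\ \floor{(n+k-1)^c}
\end{equation}
of consecutive terms of a Piatetski-Shapiro sequence, where $c>1$ is not an integer.

Deshouillers, Drmota, M\"ullner and Spiegelhofer~\cite{DDMS} studied these blocks modulo an integer $m\ge2$. They found that the blocks are uniformly distributed when $k\le c+1$, and that some patterns of residues are missing when $k$ is large. This is the local side of a global question: how often are all the numbers in~\eqref{block} prime? For a polynomial in place of $\floor{n^c}$, this is the subject of the conjectures of Schinzel and of Bateman and Horn. We answer the question for every $k$ and almost every $c>8/3$. Precise statements are given in Section~\ref{sec_results}.

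The case $k=1$ has a long history. Piatetski-Shapiro~\cite{PS} obtained the formula
\[
\Card\{n\le N:\floor{n^c}\text{ is prime}\}\sim\frac N{c\log N}
\]
for $1<c<12/11$, and Rivat and Sargos~\cite{RS} reached $c<2817/2426$; see also~\cite{GGL}. For larger $c$ one turns to metric results. Leitmann and Wolke~\cite{LW} proved the formula for almost all $c\in(1,2)$. For almost all $c>1$, Deshouillers~\cite{D} showed that the sequence contains infinitely many primes, and Balog~\cite{Ba} showed that $n$ may be taken prime as well.

Much less is known about long blocks. Deshouillers, Drmota and M\"ullner~\cite{DDM} found arbitrarily long blocks of pairwise coprime terms for $1<c<2$. The literature does not seem to contain a result on long blocks of prime terms, or on correlations of arbitrary order of the Liouville function along $\floor{n^c}$.

A related line of research concerns random polynomials. Skorobogatov and Sofos~\cite{SS} and Browning, Sofos and Ter\"av\"ainen~\cite{BST} proved averaged forms of the conjectures of Schinzel, Bateman--Horn and Chowla. There the range of $n$ is limited in terms of the height of the polynomial, so that no individual polynomial is shown to take infinitely many prime values. In our setting there is a single random parameter. It is chosen once, and then $N$ tends to infinity.

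\section{Results}\label{sec_results}

Let $h=(h_1,\ldots,h_k)$ be a tuple of distinct non-negative integers and let $d\ge1$ be an integer. Put
\[
V=\{(P(h_1),\ldots,P(h_k)):P\in\R[x],\ \deg P\le d\},\qquad \Gamma=V\cap\Z^k,
\]
so that $\Gamma$ is a lattice in $V$. For $a\in\Z^k$ and a prime $p$, let $\rho_a(p)$ be the proportion of those $\ell\in\Gamma/p\Gamma$ for which $p$ divides $\prod_i(a_i+\ell_i)$. Our singular series is
\begin{equation}\label{sing}
\mathfrak S_d(h)=\int_{V/\Gamma}\ \prod_p\frac{1-\rho_{\floor{\tau}}(p)}{(1-1/p)^k}\,d\tau .
\end{equation}
Here $d\tau$ is the Haar probability measure, and the integer part is taken in each coordinate. The integrand takes finitely many values, each of them an absolutely convergent product. We write $\Lambda$ for the von Mangoldt function.

\begin{theorem}\label{thm_primes}
For almost every $c>8/3$ the following holds. For every $k\ge1$, every tuple $h$ of $k$ distinct non-negative integers and every $A>0$,
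\begin{equation}\label{eq_primes}
\sum_{n\le N}\prod_{i=1}^k\Lambda\bigl(\floor{(n+h_i)^c}\bigr)=\mathfrak S_{\floor c}(h)\,N+O_{c,h,A}\Bigl(\frac N{(\log N)^A}\Bigr),
\end{equation}
and
\[
\Card\{n\le N:\floor{(n+h_1)^c},\ldots,\floor{(n+h_k)^c}\text{ are all prime}\}\sim\mathfrak S_{\floor c}(h)\frac N{(c\log N)^k}.
\]
The constant $\mathfrak S_{\floor c}(h)$ is always positive, and it equals $1$ when $k\le c+1$.
\end{theorem}

Thus almost all of these sequences, although they are sparser than the squares, contain arbitrarily long strings of consecutive prime terms. For $k>c+1$ the irregularities modulo $m$ show up in the constant. For instance, sorting the blocks by their third difference, one finds
\[
\mathfrak S_2(0,1,2,3)=\frac89\prod_{p\ge5}\Bigl(1+\frac1{(p-1)^3}\Bigr)+\frac13\prod_{p\ge5}\Bigl(1-\frac1{(p-1)^4}\Bigr)=1.24\ldots
\]

Our second result concerns the Liouville function $\lambda$ and covers all exponents.

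\begin{theorem}\label{thm_chowla}
Let $1<c_1<c_2$, let $k\ge1$, and let $h_1,\ldots,h_k$ be distinct non-negative integers. Then
\[
\lim_{N\to\infty}\int_{c_1}^{c_2}\Bigl|\frac1N\sum_{n\le N}\prod_{i=1}^k\lambda\bigl(\floor{(n+h_i)^c}\bigr)\Bigr|\,dc=0.
\]
Moreover, there is a sequence $N_j\to\infty$ such that, for almost every $c>1$ and every $k$, the frequency of each block of $\{-1,1\}^k$ in $(\lambda(\floor{n^c}))_{n\le N_j}$ tends to $2^{-k}$. In particular, $(\lambda(\floor{n^c}))_n$ has subword complexity $2^k$ for almost every $c>1$.
\end{theorem}

Both theorems follow from an inequality for arbitrary bounded sequences. The Gowers norm which appears in it is recalled in Section~\ref{sec_notation}.

\begin{theorem}\label{thm_control}
Let $1<c_1<c_2$ and $0<\theta<1-1/c_1$, and let $h_1,\ldots,h_k$ be distinct non-negative integers. There exist an integer $s\ge2$ and $\eta>0$ such that, for $2\le N<N'\le2N$ and all functions $f_1,\ldots,f_k:\Z\to\C$ bounded by $1$,
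\[
\int_{c_1}^{c_2}\Bigl|\frac1N\sum_{N<n\le N'}\prod_{i=1}^kf_i\bigl(\floor{(n+h_i)^c}\bigr)\Bigr|\,dc\ll_{c_1,c_2,\theta,h}\ \mathcal U^{\eta}+N^{-\eta},
\]
where
\[
\mathcal U=\sup_{N\le X\le N^{c_2+1}}\frac1X\int_X^{2X}\|f_1\|_{U^s(x,x+X^\theta]}\,dx.
\]
\end{theorem}

The exponent $1-1/c$ is the natural one, since a block~\eqref{block} near $x$ spans an interval of length about $x^{1-1/c}$. The arithmetic information comes from two theorems on Gowers norms in short intervals. The one for $\Lambda$ is due to Ter\"av\"ainen~\cite{T}; it requires $\theta>5/8$, which accounts for the threshold $8/3$. The one for $\lambda$ is due to Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler~\cite{MRTTZ}; it allows any $\theta>0$ but gives no rate. For this reason we obtain almost everywhere convergence in Theorem~\ref{thm_chowla} only along a subsequence.

Let us outline the proof of Theorem~\ref{thm_control}. In the variable $\log\log x$, a change of $c$ is a translation, so that Bergelson's differencing scheme~\cite{Be} applies. For large $c$, however, this only detects structure on intervals which are far too short for our knowledge of the primes. We enlarge the intervals by an induction on scales. Control at one scale allows us to replace all the functions but one by dual functions at that scale. These absorb the highest Taylor terms, and differencing the shortened polynomials gives control at a larger scale.

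Several tools in this argument are borrowed. The replacement of functions by dual functions is in the spirit of Peluse and Prendiville~\cite{PP}. The removal of correlation sequences by differencing appears in work of Frantzikinakis~\cite{F}, and was used by Frantzikinakis and Kuca~\cite{FK} to improve seminorm estimates. Our bookkeeping of coefficients is close to that of~\cite{DFKS,KKL}. Concatenation originates with Tao and Ziegler~\cite{TZ}, and we follow the quantitative argument of Kuca~\cite{K} and of Kravitz, Kuca and Leng~\cite{KKL}. We prove the forms of these tools that we need in Section~\ref{sec_tools}. Theorems~\ref{thm_primes} and~\ref{thm_chowla} are deduced from Theorem~\ref{thm_control} in Sections~\ref{sec_primes} and~\ref{sec_chowla}, and Theorem~\ref{thm_control} is proved in Section~\ref{sec_control}.

\section{Notation, trigonometric sums, box norms}\label{sec_tools}

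\subsection{Notation}\label{sec_notation}
We write $\e(x)=\exp(2\pi ix)$, $\T=\R/\Z$ and $[M]=\{1,\ldots,M\}$. The distance from $x$ to $\Z$ is $\|x\|$, and $\E$ denotes an average. A function is \emph{$1$-bounded} if it is Borel measurable and of modulus at most $1$. The number $N$ is always large in terms of the fixed parameters.

For a function $f$ on an abelian group let $\Delta_tf(v)=f(v)\overline{f(v+t)}$. For a vector $t=(t_1,\ldots,t_s)$ let
\[
\Delta_tf(v)=\Delta_{t_1}\cdots\Delta_{t_s}f(v)=\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}f(v+\epsilon\cdot t),
\]
where $\mathcal C$ is complex conjugation. The Gowers norm of $f:\Z\to\C$ on an interval $I$ is given by
\[
\|f\|_{U^s(I)}^{2^s}=\sum_{n\in\Z,\,t\in\Z^s}\Delta_t(f1_I)(n)\Big/\sum_{n\in\Z,\,t\in\Z^s}\Delta_t1_I(n).
\]
When integers $1\le R\le M$ are given, $\E_m$ is the average over $m\in[M]$. In $\E_r$ the coordinates of $r$ are independent, and each is distributed as the difference of two independent uniform elements of $[R]$. Van der Corput's inequality then reads
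\begin{equation}\label{vdc}
\abs{\E_mz(m)}^2\le\operatorname{Re}\E_r\E_mz(m)\overline{z(m+r)}+O(R/M)
\end{equation}
for $1$-bounded $z:\Z\to\C$.

\subsection{Trigonometric sums}
The following is a consequence of~\cite[Theorem 2.9]{GK}.

\begin{proposition}\label{prop_vdc}
For each integer $A\ge1$ there is $\eta>0$ with the following property. If $N^{1/A}\le F\le N^A$ and the real function $\varphi$ satisfies $|\varphi^{(j)}|\asymp FN^{-j}$ on $[N,2N]$ for $1\le j\le A+2$, then
\[
\sum_{N<n\le N'}\e(\varphi(n))\ll N^{1-\eta}\qquad(N<N'\le 2N).
\]
\end{proposition}

\begin{lemma}\label{lem_weyl}
Let $P(r)$ be a real homogeneous polynomial of degree $K\ge1$, of degree at most $1$ in each variable, and let $\vartheta$ be one of its coefficients. If $\abs{\E_r\e(P(r))}\ge\delta>0$, there is a positive integer $q\ll\delta^{-C}$ with $\|q\vartheta\|\ll\delta^{-C}R^{-K}$. The constants depend only on $K$.
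\end{lemma}

\begin{proof}
Fix suitably the variables which are absent from the monomial of $\vartheta$. Write the others as $x_j-x_j'$ and fix the $x_j'$ as well. We get $|\E_{x\in[R]^K}\e(P_1(x))|\ge\delta$, where $P_1-\vartheta x_1\cdots x_K$ has degree less than $K$. The box $[R]^K$ is a disjoint union of at most $KR^{K-1}$ progressions with difference $(1,\ldots,1)$. On one of them, of length at least $\delta R/(2K)$, the average has modulus at least $\delta/2$. There $P_1$ is a polynomial in one variable whose coefficient of degree $K$ is $\vartheta$. The inverse form of Weyl's inequality~\cite[Section 4]{GT} gives the result.
\end{proof}

\subsection{Box norms and concatenation}
For a probability measure $\mu$ on $\T$, let $\tilde\mu$ be the law of the difference of two independent samples from $\mu$. For $1$-bounded $f:\T\to\C$ put
\[
\bx f_{\mu_1,\ldots,\mu_s}=\E_t\int_\T\Delta_tf(v)\,dv,
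\]
where the $t_j$ are independent with laws $\tilde\mu_j$. This is the $2^s$-th power of a box norm. It is symmetric in the $\mu_j$, and it lies in $[0,1]$, as one sees from
\begin{equation}\label{fourier}
\bx f_{\mu_1,\ldots,\mu_s}=\E_{t_2,\ldots,t_s}\sum_{\xi\in\Z}\bigl|(\Delta_{t_2}\cdots\Delta_{t_s}f)^\wedge(\xi)\bigr|^2\,|\hat\mu_1(\xi)|^2 .
\end{equation}
We write $\bx f_{s,L}$ when each $\mu_j$ is the uniform measure on $[0,L]$. As a subscript, $\gamma[R]$ stands for the law of $\gamma x \bmod 1$, with $x$ uniform in $[R]$.

We call $f$ \emph{$B$-regular} if it is $1$-bounded and $\|f(\cdot+t)-f\|_{L^1(\T)}\le N^B|t|$ for all real $t$.

\begin{proposition}\label{prop_concat}
Given $s\ge1$, $B\ge1$ and $\eta>0$, there are $s'$ and $C$ with the following property. Let $Y\ge1$, and let $(\mu_1,\ldots,\mu_s)$ be a random list of probability measures, taking finitely many values, such that
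\[
\E|\hat\mu_j(\xi)|^2\le N^{-\eta}\qquad(1\le j\le s,\quad Y<|\xi|\le N^{B+1}).
\]
Then, for every $B$-regular $f$ and $0<L\le1/(2Y)$,
\[
\bigl(\E\bx f_{\mu_1,\ldots,\mu_s}\bigr)^C\ll_{s,B,\eta}\bx f_{s',L}+N^{-1}.
\]
\end{proposition}

\begin{proof}
Let $(\mu_j')$ be an independent copy of the list. We first show that, for any $1$-bounded $f$,
\begin{equation}\label{basic}
\bigl(\E\bx f_{\mu_1,\ldots,\mu_s}\bigr)^{2^{2s-1}}\le\E\bx f_{\mu_1*\mu_1',\,\mu_2,\ldots,\mu_s,\,\mu_2',\ldots,\mu_s'}.
\end{equation}
Remove the factor $f(v)$ by the Cauchy--Schwarz inequality in $v$. This gives
\[
\bigl(\E\bx f_{\mu_1,\ldots,\mu_s}\bigr)^2\le\E\,\E_{t,t'}\int\prod_{\epsilon\ne0}\mathcal C^{|\epsilon|}f(v+\epsilon\cdot t)\prod_{\epsilon'\ne0}\mathcal C^{|\epsilon'|+1}f(v+\epsilon'\cdot t')\,dv .
\]
For $s=1$ this is~\eqref{basic}. For $s\ge2$, fix the lists and $t_1,t_1'$. What remains is a Gowers inner product in the other $2s-2$ directions. The function at the vertex $0$ is $g(v)=\overline{f(v+t_1)}f(v+t_1')$, and the functions at the other vertices are $1$-bounded. By the Gowers--Cauchy--Schwarz inequality, the inner product is at most the box norm of $g$ in these directions. Now $g$ is a translate of $\Delta_{t_1-t_1'}f$, and $t_1-t_1'$ has law $\widetilde{\mu_1*\mu_1'}$. H\"older's inequality gives~\eqref{basic}.

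Next we prove the following claim by induction on $d$, for all $s\ge d$ at once. \emph{From independent copies $(\mu_j^{(a)})_j$ of the list one can form a new list whose entries have the shape $\mu_j^{(a)}$ with $j>d$, or $\mu_j^{(a)}*\mu_j^{(a')}$ with $j\le d$ and $a\ne a'$, such that $(\E\bx f_{\rm old})^C\le\E\bx f_{\rm new}$ for all $1$-bounded $f$. The pattern of indices and $C$ depend only on $s$ and $d$.}

The case $d=0$ is trivial. For $d\ge1$, apply~\eqref{basic} with the index $d$ in place of $1$. Fix the list $(\mu'_j)$ and the shifts $t_j'$, $j\ne d$, and absorb the operators $\Delta_{t_j'}$ into $f$. Apply the case $d-1$ to the remaining list
\[
(\mu_1,\ldots,\mu_{d-1},\mu_d*\mu_d',\mu_{d+1},\ldots,\mu_s),
\]
and average over the fixed data by H\"older's inequality. The entries which now depend on $(\mu_j')$ are the $\mu_j'$ with $j\ne d$, and some convolutions $\mu_d^{(a)}*\mu_d'$. Fix the copies $(\mu_j^{(a)})$, absorb the other entries into $f$, and apply the case $d-1$ again, with $\mu_1',\ldots,\mu_{d-1}'$ in the first positions. This proves the claim.

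For $d=s$, independence shows that the new list satisfies our hypothesis with $2\eta$ in place of $\eta$. After a bounded number of repetitions we reach a list $(\nu_1,\ldots,\nu_{s'})$ with
\[
\bigl(\E\bx f_{\mu_1,\ldots,\mu_s}\bigr)^C\le\E\bx f_{\nu_1,\ldots,\nu_{s'}},\qquad \E\sum_{Y<|\xi|\le N^{B+1}}|\hat\nu_j(\xi)|^2\ll N^{-1}.
\]
We use~\eqref{fourier} for this list. The function $g=\Delta_{t_2}\cdots\Delta_{t_{s'}}f$ satisfies $\|g(\cdot+t)-g\|_2^2\ll N^B|t|$. Averaging over $|t|\le N^{-B-1}$, we see that the frequencies $|\xi|>N^{B+1}$ contribute $O(1/N)$. So do, on average, those with $Y<|\xi|\le N^{B+1}$. For $|\xi|\le Y$, the uniform measure $\mu$ on $[0,L]$ has $|\hat\mu(\xi)|^2\ge1/3$. Hence we may replace $\nu_1$ by $\mu$, at the cost of a factor $3$ and an error $O(1/N)$. We do the same with $\nu_2,\ldots,\nu_{s'}$.
\end{proof}

\subsection{Dual functions and correlation sequences}
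We say that a sequence $a:\Z\to\C$ has \emph{level} $t$ if
\[
a(m)=\int_\Omega\prod_{j=1}^t\phi_j(y+P_j(m))\,dy,
\]
where $\Omega$ is a torus with its Haar probability measure, the $\phi_j$ are $1$-bounded, and the $P_j:\Z\to\Omega$ are polynomials of degree at most $t$. Constants of modulus at most $1$ have level $1$. Shifts and conjugation preserve the level, and levels add under products.

For $1$-bounded $F:\T\to\C$ and $0<L\le 1$, the \emph{dual function} is
\[
\mathcal D_{s,L}F(v)=L^{-s}\int_{[-L,L]^s}\prod_{j=1}^s\Bigl(1-\frac{|y_j|}L\Bigr)\prod_{\epsilon\ne0}\mathcal C^{|\epsilon|}F(v+\epsilon\cdot y)\,dy .
\]
It satisfies $\int F\cdot\mathcal D_{s,L}F=\bx F_{s,L}$. If $F$ is $B$-regular, so is $4^{-s}\mathcal D_{s,L}F$. Since each $\epsilon\cdot y$ has density at most $1/L$, we then also have
\begin{equation}\label{lip}
\abs{\mathcal D_{s,L}F(v)-\mathcal D_{s,L}F(v')}\le2^sL^{-1}N^B|v-v'| .
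\end{equation}

\begin{lemma}\label{lem_dual}
Let $Z$ be a real polynomial of degree at most $D$. There is a $1$-bounded function $g$ on $\T\times\Z$ such that $g(v,\cdot)$ has level $2^s+D$ for every $v$, and
\[
g(v,m)=4^{-s}\mathcal D_{s,L}F(v+Z(m))\qquad\text{whenever }|Z(m)|\le L.
\]
\end{lemma}

\begin{proof}
Identify $\Omega=(\R/4L\Z)^s$ with $[-2L,2L)^s$. Take $\phi_0(y)=\prod_j\max(0,1-|y_j|/L)$ and $P_0=0$. For $\epsilon\ne0$ take $\phi_\epsilon(y)=\mathcal C^{|\epsilon|}F(v+\epsilon\cdot y)$, and let $P_\epsilon(m)$ be $Z(m)$ times the $j$-th unit vector, for some $j$ with $\epsilon_j=1$. If $\phi_0(y)\ne0$ and $|Z(m)|\le L$, then $y+P_\epsilon(m)$ stays in $[-2L,2L)^s$. This gives the formula.
\end{proof}

\subsection{A differencing scheme}\label{sec_scheme}
Fix $k\ge2$ and $K\ge1$. A \emph{label} of length $T\ge0$ is a map $\alpha$ from the set of subsets of $[T]$ to $[k]$. Given polynomials $Q_1,\ldots,Q_k$ of degree at most $K$, with values in $\R$ or in a torus, and $r\in\Z^T$, we put
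\[
Q_\alpha=\sum_{S\subseteq[T]}\Bigl(\prod_{j\in S}\partial_{r_j}\Bigr)Q_{\alpha(S)},\qquad\text{where }\partial_rQ(m)=Q(m+r)-Q(m).
\]
Let $d(\alpha,\alpha')$ be the maximum of $0$ and of the numbers $K-|S|$ with $\alpha(S)\ne\alpha'(S)$. This distance satisfies the ultrametric inequality, and $Q_\alpha-Q_{\alpha'}$ has degree at most $d(\alpha,\alpha')$.

We consider finite families of labels of a common length, with one marked member $\alpha_*$. The members at distance $0$ from a given member form its \emph{cluster}. The initial family consists of the $k$ labels of length $0$, and $\alpha_*(\emptyset)=1$.

A \emph{move} has a \emph{centre} $\zeta$, which is a member outside the marked cluster, and an \emph{order} $\ell\ge1$. It deletes the cluster of $\zeta$. It replaces every other member $\alpha$ by the $2^\ell$ labels $\alpha^E$ of length $T+\ell$, where $E\subseteq[T+\ell]\setminus[T]$, defined by
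\[
\alpha^E(S\cup S')=\begin{cases}\alpha(S)&\text{if }S'\subseteq E,\\ \zeta(S)&\text{otherwise}\end{cases}\qquad(S\subseteq[T],\ S'\subseteq[T+\ell]\setminus[T]).
\]
The new marked member is $\alpha_*^\emptyset$. With the auxiliary label $\zeta^+(S\cup S')=\zeta(S)$ we have
\begin{equation}\label{move}
(Q_{\alpha^E}-Q_{\zeta^+})(m)=(Q_\alpha-Q_\zeta)\Bigl(m+\sum_{j\in E}r_j\Bigr).
\end{equation}
The following facts are immediate from the definitions:
\begin{enumerate}
\item[(a)] $d(\alpha^E,\zeta^+)=d(\alpha,\zeta)$;
\item[(b)] $d(\alpha^E,\alpha^\emptyset)=d(\alpha,\zeta)-1$ if $E\ne\emptyset$;
\item[(c)] $d(\alpha^E,\alpha'^{E'})\ge d(\alpha,\alpha')$, with equality if $E=E'$.
\end{enumerate}

\begin{lemma}\label{lem_scheme}
There is a rule for choosing the centres such that, whatever orders are used, the family is reduced to the marked cluster after finitely many moves. At some stage of this process the family has diameter $1$ and the marked cluster has a single member.
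\end{lemma}

\begin{proof}
The first centre is any unmarked member. After a move with centre $\zeta$, consider the members nearest to $\zeta^+$, say at distance $e_0\ge1$. Among them let the next centre $\zeta'$ be one farthest from the marked member.

We check by induction that the distance from the centre to the marked member equals the diameter. If this holds for $\zeta$, then by (a) the new marked member has the largest distance $e_1$ from $\zeta^+$. If $e_0<e_1$, its distance from $\zeta'$ is also $e_1$, and this is the diameter. If $e_0=e_1$, all members were candidates for $\zeta'$, and we conclude by the ultrametric inequality. In particular, the rule gives a legitimate centre as long as the diameter is positive.

For $1\le e\le K$, divide the members at distance $e$ from a given label into classes, two members being equivalent if their distance is less than $e$. Let $w_e$ be the number of classes, and call $(w_K,\ldots,w_1)$ the type relative to that label. By (a), (b) and (c), the type of the new family relative to $\zeta^+$ is that of the old family relative to $\zeta$. Passing from $\zeta^+$ to $\zeta'$ preserves $w_e$ for $e>e_0$ and lowers $w_{e_0}$ by one. So the type relative to the centre decreases lexicographically, and the process ends.

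Finally, suppose that the diameter is at least $2$ and that the marked cluster has a single member. By (b) and (c), after the next move the diameter is at least $1$ and the marked cluster still has a single member. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem_remove}
For each $t$ there is $\ell\ge2$ such that, for every sequence $a$ of level $t$ and every $1$-bounded $z:\Z\to\C$,
\[
\abs{\E_ma(m)z(m)}^{2^\ell}\le\operatorname{Re}\E_{r_1,\ldots,r_\ell}\E_m\Delta_rz(m)+O_t(R/M).
\]
\end{lemma}

\begin{proof}
We may assume $t\ge2$. Add a factor equal to $1$ to the integral which defines $a$, give it the index $1$, and denote the polynomials by $Q_i$. We run the scheme with $k=t+1$, $K=t$ and moves of order $1$. At each stage we have an average
\[
A_T=\E_{r_1,\ldots,r_T}\E_m\Delta_rz(m)\int_\Omega\prod_\alpha\phi_\alpha(y+Q_\alpha(m))\,dy,
\]
where $\phi_\alpha$ is $\phi_{\alpha(\emptyset)}$ or its conjugate. After the substitution $y\mapsto y-Q_\zeta(m)$, the factors in the cluster of $\zeta$ do not depend on $m$. We remove them by the Cauchy--Schwarz inequality and use~\eqref{vdc} and~\eqref{move}. This gives $|A_T|^2\le\operatorname{Re}A_{T+1}+O(R/M)$. At the end, which takes at least two moves, every label has $\alpha(\emptyset)=1$, so the integral is $1$.
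\end{proof}

We now run the scheme again, with Lemma~\ref{lem_remove} in place of~\eqref{vdc}. What matters in the next statement is that the directions $\gamma_j$ involve only the polynomials $Q_i$, and not those hidden in the functions $g_i$.

\begin{proposition}\label{prop_pet}
Given $k\ge2$, $K\ge1$ and $t\ge1$, there are integers $T,s,C$ and expressions
\begin{equation}\label{gamma}
\gamma_j=\sum_{S\subseteq[T],\ |S|=K-1}\bigl(\beta_{i(j,S)}-\beta_{i'(j,S)}\bigr)\prod_{l\in S}r_l\qquad(1\le j\le s),
\end{equation}
each having $i(j,S)\ne i'(j,S)$ for at least one $S$, with the following property.

Let $Q_1,\ldots,Q_k$ be real polynomials of degree at most $K$, and let $\beta_i$ be the $K$-th derivative of $Q_i$. Let $G:\T\to\C$ and $g_2,\ldots,g_k:\T\times\Z\to\C$ be $1$-bounded, and suppose that $g_i(v,\cdot)$ has level $t$ for all $i$ and $v$. Then
\[
\Bigl|\E_m\int_\T G(v+Q_1(m))\prod_{i=2}^kg_i(v+Q_i(m),m)\,dv\Bigr|^C\ll_{k,K,t}\E_r\bx G_{\gamma_1[R],\ldots,\gamma_s[R]}+\frac RM .
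\]
\end{proposition}

\begin{proof}
Put $g_1(v,m)=G(v)$. To a family $\mathcal F$ arising in the scheme we attach an average
\[
A(\mathcal F)=\E_r\E_m\int_\T\prod_{\alpha\in\mathcal F}g_\alpha(v+Q_\alpha(m),m)\,dv .
\]
Here $g_\alpha$ is $g_{\alpha(\emptyset)}$, possibly conjugated, with its second argument shifted by a sum of coordinates of $r$. Substitute $v\mapsto v-Q_\zeta(m)$, where $\zeta$ is the next centre. For fixed $r$ and $v$, the product over the cluster of $\zeta$ is then a sequence in $m$ of level $t|\mathcal F|$. Let $\ell$ be given by Lemma~\ref{lem_remove} for this level, and let $\mathcal F'$ result from the move of order $\ell$. H\"older's inequality, Lemma~\ref{lem_remove} and~\eqref{move} give
\[
|A(\mathcal F)|^{2^\ell}\le\operatorname{Re}A(\mathcal F')+O(R/M).
\]
The whole sequence of families depends only on $k$, $K$ and $t$.

Consider the stage described in Lemma~\ref{lem_scheme}, and let $T$ be the length of its labels. The marked cluster contributes the single factor $G(v+Q_{\alpha_*}(m))$. For any other member $\alpha$, the polynomial $Q_\alpha-Q_{\alpha_*}$ has degree at most $1$, with slope
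\[
\sum_{|S|=K-1}\bigl(\beta_{\alpha(S)}-\beta_{\alpha_*(S)}\bigr)\prod_{l\in S}r_l .
\]
As $d(\alpha,\alpha_*)=1$, this has the form~\eqref{gamma}. Each later move deletes one cluster, with slope $\gamma$ say, and leaves the slopes of the others relative to the marked one unchanged. By~\eqref{move}, it applies $\Delta_{-\gamma r'}$ to the product over the marked cluster, once for each new variable $r'$. So the final average is $\E_r\bx G_{\gamma_1[R],\ldots,\gamma_s[R]}$, where the $\gamma_j$ are the above slopes, with repetitions.
\end{proof}

\section{Proof of Theorem~\ref{thm_primes}}\label{sec_primes}

In this section and the next we assume Theorem~\ref{thm_control}. We compare $\Lambda$ with
\[
\Lambda_w(n)=\prod_{p\le w}\frac{1_{p\nmid n}}{1-1/p},\qquad w=\exp\bigl((\log N)^{1/10}\bigr).
\]
We twice use the fundamental lemma of the sieve~\cite[Chapter 6]{IK}, in bounded dimension, with sifting limit $w$ and with level a fixed power of $N$. Its relative error is then $O(\exp(-\sqrt{\log N}))$.

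\subsection{The main term}

\begin{lemma}\label{lem_main}
Let $c>1$ be non-integral and $d=\floor c$. For $N<N'\le2N$,
\[
\sum_{N<n\le N'}\prod_{i=1}^k\Lambda_w\bigl(\floor{(n+h_i)^c}\bigr)=\mathfrak S_d(h)(N'-N)+O_{c,h}(N/w).
\]
Moreover $\mathfrak S_d(h)>0$, and $\mathfrak S_d(h)=1$ if $k\le d+1$.
\end{lemma}

\begin{proof}
The vector
\[
z(n)=\sum_{j=0}^d\binom cjn^{c-j}(h_1^j,\ldots,h_k^j)\in V
\]
differs from $((n+h_i)^c)_i$ by $O(N^{\{c\}-1})$. Let $y(n)\in\R^g$ be its coordinates in a basis of $\Gamma$. Let $m\ge1$ be an integer and $\xi\in\Z^g\setminus\{0\}$, with $m,\|\xi\|_\infty\le N^{\{c\}/2}$. The vectors $(h_i^j)_i$ lie in $\Gamma$ and span $V$. Therefore
\[
\frac{\xi\cdot y(n)}m=\sum_{j=0}^d\frac{\xi_j'}m\binom cjn^{c-j},
\]
with integers $\xi_j'\ll\|\xi\|_\infty$, not all zero. The first non-zero term dominates the others, also after differentiation, and its size is $\gg N^{\{c\}/2}$. So Proposition~\ref{prop_vdc} applies. We combine it with the Erd\H os--Tur\'an--Koksma inequality and the usual passage from boxes to convex sets~\cite[Chapter 2]{KN}. For some $\eta>0$, all these $m$ and every convex $\mathcal K\subseteq[0,1)^g$, we obtain
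\begin{equation}\label{convex}
\Card\{N<n\le N':y(n)/m\in\mathcal K+\Z^g\}=\operatorname{vol}(\mathcal K)(N'-N)+O(N^{1-\eta}).
\end{equation}

Write $z(n)=\ell(n)+\tau(n)$, with $\ell(n)\in\Gamma$ and $\tau(n)$ in the fundamental parallelepiped of our basis. The conditions $\floor\tau=a$ cut this parallelepiped into finitely many convex pieces, of relative volumes $\pi(a)$. No coordinate vanishes identically on $V$, since $(1,\ldots,1)\in\Gamma$. Apply~\eqref{convex} with $m=1$ to the slabs where a coordinate of $\tau$ is within $O(N^{\{c\}-1})$ of an integer. After decreasing $\eta$, we find that
\[
\bigl(\floor{(n+h_i)^c}\bigr)_i=\ell(n)+\floor{\tau(n)}
\]
for all but $O(N^{1-\eta})$ values of $n$. Also by~\eqref{convex}, for squarefree $m\le N^{\{c\}/2}$, the number of $n$ with $\floor{\tau(n)}=a$ and $m\mid\prod_i(a_i+\ell_i(n))$ is
\[
\pi(a)(N'-N)\prod_{p\mid m}\rho_a(p)+O(m^gN^{1-\eta}).
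\]
The lattice $\Gamma$ contains $(1,\ldots,1)$ and $h$. So the linear forms $\ell_i$ on $\Gamma/p\Gamma$ are non-zero, and they are pairwise independent for large $p$. It follows that $\rho_a(p)\le k/p$ and $\rho_a(p)=k/p+O(p^{-2})$.

By the fundamental lemma, the number of $n$ with $\floor{\tau(n)}=a$ for which no $a_i+\ell_i(n)$ has a prime factor $p\le w$ is
\[
\pi(a)(N'-N)\prod_{p\le w}(1-\rho_a(p))+O\bigl(N\exp(-\sqrt{\log N})\bigr).
\]
(If $\rho_a(p)=1$ for some $p$, both this number and the main term vanish.) We multiply by $\prod_{p\le w}(1-1/p)^{-k}$, complete the product with a relative error $O(1/w)$, and sum over $a$. This gives the formula.

The point $(1/2,\ldots,1/2)$ lies in $V$, so $\floor\tau=0$ on a non-empty open subset of $V$. The choice $\ell=(1,\ldots,1)$ shows that $\rho_0(p)<1$ for all $p$. Hence $\mathfrak S_d(h)>0$. If $k\le d+1$, then $\Gamma=\Z^k$ and each factor in~\eqref{sing} is $1$.
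\end{proof}

\subsection{Gowers norms of the primes}
We use the following theorem of Ter\"av\"ainen~\cite{T}; see also~\cite[Theorem 3.2]{RT}. Let $s\ge2$ and let $\varepsilon>0$ be small. There is $\delta_0>0$ such that, for $x^{5/8+\varepsilon}\le H\le x^{1-\varepsilon}$ and $w\le\exp((\log x)^{1/10})$,
\begin{equation}\label{tera}
\|\Lambda-\widetilde\Lambda_w\|_{U^s(x,x+H]}\ll_{s,\varepsilon}w^{-2^{-s-2}}+\exp\bigl(-(\log x)^{\delta_0}\bigr).
\end{equation}
Here $\widetilde\Lambda_w$ is the Siegel-corrected model. It equals $\Lambda_w$ if there is no exceptional zero. Otherwise $\widetilde\Lambda_w(n)=\Lambda_w(n)(1-\chi(n)n^{\beta-1})$, where $\beta<1$ is the exceptional zero of $L(\cdot,\chi)$. We only use that $\chi$ is a real primitive non-principal character of conductor $q\le x^{o(1)}$. We remove the correction by the argument of Tao and Ter\"av\"ainen~\cite{TT}.

\begin{lemma}\label{lem_gowers}
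Fix $s\ge2$, a small $\varepsilon>0$, and $A,B\ge1$. For $N\le x\le N^B$ and $x^{5/8+\varepsilon}\le H\le x^{1-\varepsilon}$,
\[
\|\Lambda-\Lambda_w\|_{U^s(x,x+H]}\ll(\log N)^{-A}.
\]
\end{lemma}

\begin{proof}
On our interval $n^{\beta-1}=x^{\beta-1}+O(x^{-\varepsilon})$. In view of~\eqref{tera}, it is enough to show that
\begin{equation}\label{siegel}
x^{\beta-1}\|\chi1_{(\cdot,W)=1}\|_{U^s(x,x+H]}\ll(\log N)^{-A-1},
\end{equation}
where $W$ is the product of the primes $p\le w$ which do not divide $q$.

The points $(n,t)\in\R^{s+1}$ with all $n+\epsilon\cdot t$ in $(x,x+H]$ form a convex body $\mathcal K$ of volume $\asymp H^{s+1}$. Count its lattice points in a given class modulo $q$ for which all $n+\epsilon\cdot t$ are coprime to $W$. By the fundamental lemma, their number is
\[
\operatorname{vol}(\mathcal K)\,q^{-s-1}\bigl(\varrho+O(\exp(-\sqrt{\log N}))\bigr),
\]
where $\varrho\in[0,1]$ does not depend on the class. Hence
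\[
\|\chi1_{(\cdot,W)=1}\|^{2^s}_{U^s(x,x+H]}\ll\abs{\E_{n,t\bmod q}\,\Delta_t\chi(n)}+\exp(-\sqrt{\log N}).
\]
The last average factors over the prime powers in $q$, and $q$ is an odd squarefree number times a divisor of $8$. For odd $p\mid q$, the numbers $\epsilon\cdot t$ are distinct modulo $p$ for all but a proportion $O(1/p)$ of the $t$. By Weil's bound, the factor at $p$ is therefore $O(p^{-1/2})$, and the average is $O(q^{-1/3})$. This proves~\eqref{siegel} if $q$ exceeds a suitable power of $\log N$. For smaller $q$, Siegel's theorem gives $x^{\beta-1}\ll\exp(-\sqrt{\log N})$.
\end{proof}

\subsection{End of the proof}
It suffices to treat one tuple $h$ and one interval $[c_1,c_2]$ with $c_1>8/3$. Choose $\theta$ with $5/8<\theta<1-1/c_1$, and put
\[
\mathcal E(N,N';c)=\sum_{N<n\le N'}\Bigl(\prod_i\Lambda\bigl(\floor{(n+h_i)^c}\bigr)-\prod_i\Lambda_w\bigl(\floor{(n+h_i)^c}\bigr)\Bigr).
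\]
We write the difference as a sum of $k$ products, each with one factor $\Lambda-\Lambda_w$. We restrict all functions to $[1,N^{c_2+2}]$, where they are $O(\log N)$, and normalize them. Theorem~\ref{thm_control}, with the factor $\Lambda-\Lambda_w$ placed first, and Lemma~\ref{lem_gowers} give
\[
\int_{c_1}^{c_2}\abs{\mathcal E(N,N';c)}\,dc\ll_{A'}N(\log N)^{-A'}\qquad\text{for every }A'.
\]
Let $A$ be a positive integer, $N=2^j$, and let $N'$ run through the points $N(1+lj^{-A})$ with $1\le l\le j^A$. Taking $A'=2A+2$, we see that the set of $c$ with $|\mathcal E(N,N';c)|>Nj^{-A}$ at one of these points has measure $O(j^{-2})$. Between two consecutive points, $\mathcal E$ changes by $O(Nj^{k-A})$. By the Borel--Cantelli lemma, for almost every $c$ and all $A$,
\[
\max_{2^j<N'\le2^{j+1}}\abs{\mathcal E(2^j,N';c)}\ll_{c,h,A}2^jj^{k-A}.
\]
Lemma~\ref{lem_main} and a summation over $j$ now give~\eqref{eq_primes}.

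The set of $c\in[c_1,c_2]$ with $\floor{n^c}=m$ has measure $O(1/m)$. So the set of $c$ for which $\floor{n^c}$ is a perfect power has measure $O(n^{-c_1/2})$, which is summable. For almost every $c$, therefore, only finitely many terms of the sequence are proper prime powers. The second formula of Theorem~\ref{thm_primes} follows from~\eqref{eq_primes} by partial summation. \qed

\section{Proof of Theorem~\ref{thm_chowla}}\label{sec_chowla}

By~\cite[Corollary 1.6]{MRTTZ}, for fixed $s$ and $0<\theta<1$,
\[
\int_X^{2X}\|\lambda\|_{U^s(x,x+X^\theta]}\,dx=o(X)\qquad(X\to\infty).
\]
So $\mathcal U$ tends to $0$ with $1/N$ when $f_1=\lambda$ in Theorem~\ref{thm_control}. A dyadic decomposition of $[1,N]$ gives the first assertion.

For $j\ge2$, choose $N_j\ge j$ so large that the integrals over $[1+1/j,j]$, summed over all non-empty sets of shifts in $\{0,\ldots,j\}$, are at most $2^{-j}$. Then, for almost every $c>1$, all the correlations tend to $0$ along $(N_j)$. The indicator of an occurrence of the block $(\epsilon_0,\ldots,\epsilon_{k-1})$ at position $n$ is
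\[
2^{-k}\prod_{i=0}^{k-1}\bigl(1+\epsilon_i\lambda(\floor{(n+i)^c})\bigr).
\]
Expanding the product finishes the proof. \qed

\section{Proof of Theorem~\ref{thm_control}}\label{sec_control}

We put
\[
b(x)=\log\frac{\log x}{\log N},\qquad\text{so that}\qquad b(x^c)=b(x)+\log c .
\]
For fixed $j\ge1$ we have $b^{(j)}(x)\sim(-1)^{j-1}(j-1)!/(x^j\log x)$ as $x\to\infty$. Hence, for $N\le x\le3N$, distinct $h,h'\in[0,N]$ and fixed $j\ge0$,
\begin{equation}\label{deriv}
\bigl|b^{(j)}(x+h)-b^{(j)}(x+h')\bigr|\asymp\frac{|h-h'|}{N^{j+1}\log N}.
\end{equation}

\subsection{Induction on scales}
For functions $G_i$ on $\T$ and shifts $h_i$, let
\[
I(G_1,\ldots,G_k)=\E_{N<n\le2N}\int_\T\prod_{i=1}^kG_i(v+b(n+h_i))\,dv .
\]

\begin{proposition}\label{prop_scales}
Let $k\ge2$, $B\ge1$ and $\sigma>1$. There are $s$ and $\eta>0$ such that, for all distinct integers $h_1,\ldots,h_k\in[0,N^\eta]$ and all $B$-regular functions $G_1,\ldots,G_k$,
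\[
\abs{I(G_1,\ldots,G_k)}\ll_{k,B,\sigma}\bigl(\bx{G_1}_{s,N^{-\sigma}}\bigr)^\eta+N^{-\eta}.
\]
\end{proposition}

\begin{proof}
Fix $k$ and $B$, and call $\sigma>1$ \emph{admissible} if the conclusion holds. By symmetry, it then holds with any $G_i$ in place of $G_1$. Every $\sigma\ge B+1$ is admissible, because then
\[
\bx{G_1}_{1,N^{-\sigma}}=\|G_1\|_2^2+O(1/N)\ge|I|^2+O(1/N).
\]
Let $\sigma_0\ge1$ be the least number such that all $\sigma>\sigma_0$ are admissible, and assume that $\sigma_0>1$. Choose an integer $K\ge2(\sigma_0-1)$ and put
\[
\kappa=\frac{\sigma_0-1}{K+1/2}<\frac12,\qquad L=N^{-\sigma_0-\kappa/4},\qquad M=\floor{N^{1-\kappa}},\qquad R=\floor{MN^{-\kappa/(8K)}}.
\]
We shall show that every $\sigma\ge\sigma_0-\kappa/5$ is admissible, which is a contradiction.

Let $\eta>0$ be small enough in terms of $k$, $B$, $\sigma_0$ and $K$. We may suppose that $\delta=|I(G_1,\ldots,G_k)|$ is at least $N^{-\eta}$. The exponents $C_1,C_2,\ldots$ below do not depend on $\eta$.

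\medskip
\noindent\emph{Step 1: passing to dual functions.}
Let $s$ correspond to the admissible number $\sigma_0+\kappa/4$. We have $I=k\int G_2F$, where
\[
F(v)=\frac1k\E_{N<n\le2N}\prod_{i\ne2}G_i\bigl(v+b(n+h_i)-b(n+h_2)\bigr)
\]
is $B$-regular. By the Cauchy--Schwarz inequality,
\[
I(G_1,\overline F,G_3,\ldots,G_k)=k\|F\|_2^2\ge\delta^2/k.
\]
Admissibility, applied to the second function, gives $\bx F_{s,L}\gg\delta^{C_1}$. In other words,
\[
I(G_1,4^{-s}\mathcal D_{s,L}F,G_3,\ldots,G_k)=4^{-s}k\bx F_{s,L}\gg\delta^{C_1}.
\]
We repeat this with the indices $3,\ldots,k$. We obtain $B$-regular functions $D_i=4^{-s}\mathcal D_{s,L}F_i$, with $1$-bounded $F_i$, such that
\begin{equation}\label{step1}
\abs{I(G_1,D_2,\ldots,D_k)}\gg\delta^{C_2}.
\end{equation}

\medskip
\noindent\emph{Step 2: shortening the Taylor expansion.}
Let $D=K+1+\lceil B/\kappa\rceil$. For $N<n\le2N$ and $m\in[M]$, Taylor's formula and~\eqref{deriv} give
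\[
b(n+m+h_i)-b(n+m+h_1)=Q_{i,n}(m)+Z_{i,n}(m)+O(N^{-B-1}).
\]
Here $Q_{i,n}$ consists of the terms of degree at most $K$, and $Z_{i,n}$ of those of degrees $K+1,\ldots,D$. We have $Q_{1,n}=0$ and
\[
Z_{i,n}(m)\ll N^{\eta-1-\kappa(K+1)}=N^{\eta-\sigma_0-\kappa/2},
\]
so that $|Z_{i,n}(m)|\le L$. By Lemma~\ref{lem_dual}, for $m\in[M]$ we can write $D_i(v+Z_{i,n}(m))=g_{i,n}(v,m)$, where $g_{i,n}(v,\cdot)$ has level $2^s+D$.

In~\eqref{step1} we replace $n$ by $n+m$, average over $m$ and translate $v$. Regularity disposes of the error in Taylor's formula, and we find
\[
I(G_1,D_2,\ldots,D_k)=\E_n\E_m\int_\T G_1(v)\prod_{i=2}^kg_{i,n}(v+Q_{i,n}(m),m)\,dv+O(N^{-\kappa}).
\]
We apply Proposition~\ref{prop_pet} for each $n$, and then H\"older's inequality. This yields
\begin{equation}\label{step2}
\E_n\E_r\bx{G_1}_{\gamma_1[R],\ldots,\gamma_{s_1}[R]}\gg\delta^{C_3}.
\end{equation}
The $\gamma_j=\gamma_j(n,r)$ are given by~\eqref{gamma}, with $\beta_i=b^{(K)}(n+h_i)-b^{(K)}(n+h_1)$ and with a pattern of indices independent of $n$.

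\medskip
\noindent\emph{Step 3: the directions are well distributed.}
Put $Y=N^{\sigma_0-\kappa/4}$. We claim that there is $\varepsilon>0$, independent of $\eta$, such that
\begin{equation}\label{step3}
\E_n\E_{r_0,r}\,\e\bigl(\xi r_0\gamma_j(n,r)\bigr)\ll N^{-\varepsilon}\qquad(1\le j\le s_1,\quad Y<|\xi|\le N^{B+1}).
\end{equation}
The phase is homogeneous of degree $K$ in $(r_0,r)$, and of degree at most $1$ in each variable. One of its coefficients is $\xi\beta(n)$, where $\beta(x)=b^{(K)}(x+h_i)-b^{(K)}(x+h_{i'})$ for some fixed $i\ne i'$. Suppose that the inner average is at least $N^{-\varepsilon}$ for some $n$. By Lemma~\ref{lem_weyl}, there is a positive integer $q\le N^{C_4\varepsilon}$, with $C_4=C_4(K)$, such that
\begin{equation}\label{near}
\|q\xi\beta(n)\|\le\omega:=N^{C_4\varepsilon}R^{-K}.
\end{equation}
Fix $q$ and let $\varphi=q\xi\beta$. By~\eqref{deriv} we have $|\varphi^{(l)}|\asymp\Phi N^{-l}$ on $[N,2N]$ for each fixed $l\ge0$, where
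\[
\Phi=\frac{q|\xi||h_i-h_{i'}|}{N^{K+1}\log N}\le N^{B+1}.
\]
Since $\sigma_0-1-K\kappa=\kappa/2$, we have $\Phi R^K\gg N^{\kappa/8}/\log N$. Also $R\gg N^{7/16}$. For small $\varepsilon$ it follows that $\omega=o(\Phi)$ and $\omega\le N^{-1/4}$. We count the solutions $n$ of~\eqref{near} in three cases.

\noindent(1) If $\Phi$ is below a small constant, then $\omega<|\varphi|<1/2$, and there is no solution.

\noindent(2) If $1\ll\Phi\le N^{1/4}$, the monotonic function $\varphi$ comes close to $O(\Phi)$ integers. Each of them accounts for $O(\omega N/\Phi+1)$ solutions, and the total is $O(N^{3/4})$.

\noindent(3) If $\Phi>N^{1/4}$, we apply Proposition~\ref{prop_vdc} to the multiples $l\varphi$ with $1\le l\le N$. The Erd\H os--Tur\'an inequality bounds the number of solutions by $O(\omega N+N^{1-\eta_1})$, where $\eta_1\in(0,1/4]$ depends only on $B$.

Summing over $q$, we find that the inner average in~\eqref{step3} is less than $N^{-\varepsilon}$ for all but $O(N^{1-\eta_1+C_4\varepsilon})$ values of $n$. This proves~\eqref{step3} for small $\varepsilon$.

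The left-hand side of~\eqref{step3} is the mean square, over $(n,r)$, of the $\xi$-th Fourier coefficient of $\gamma_j[R]$. So Proposition~\ref{prop_concat} applies to~\eqref{step2}. For every $\sigma\ge\sigma_0-\kappa/5$ we have $N^{-\sigma}\le1/(2Y)$, and we obtain $\bx{G_1}_{s_2,N^{-\sigma}}\gg\delta^{C_5}$ with a bounded $s_2$. Thus $\sigma$ is admissible.
\end{proof}

\subsection{From the exponent to the circle}
By subdividing $[c_1,c_2]$ we may assume that $\log(c_2/c_1)\le1/4$. Choose $\theta'$ with $\theta<\theta'<1-1/c_1$, and put
\[
\sigma=c_1(1-\theta')>1,\qquad L=N^{-\sigma},\qquad B=c_2+1.
\]
The function $b$ maps $[N^{c_1},(4N)^{c_2}]$ onto an interval $J$ of length less than $1/2$, which we regard as an arc of $\T$. Define $G_i$ by $G_i(b(x))=f_i(\floor x)$ on $J$, and by $G_i=0$ outside $J$. This is a step function with $O(N^{c_2})$ jumps, so it is $B$-regular. With $u=\log c$, the normalized sum in Theorem~\ref{thm_control} is
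\[
S(u)=\frac1N\sum_{N<n\le N'}z_n(u),\qquad\text{where }z_n(u)=\prod_{i=1}^kG_i(u+b(n+h_i)).
\]
Let $s_0$ and $\eta_0\le1/2$ be given by Proposition~\ref{prop_scales} for $2k$, $B$ and $\sigma$, and let $R_0=\floor{N^{\eta_0}/2}$. We shift $n$ by the elements of $[R_0]$, use the Cauchy--Schwarz inequality, and extend the range of $n$ by positivity. This gives
\[
\int_\T|S(u)|^2\,du\ll\E_{l,l'\in[R_0]}\E_{N<n\le2N}\int_\T z_{n+l}(u)\overline{z_{n+l'}(u)}\,du+\frac{R_0}N.
\]
For all but a proportion $O(1/R_0)$ of the pairs $(l,l')$, the $2k$ shifts $h_i+l$ and $h_i+l'$ are distinct. Hence Proposition~\ref{prop_scales} yields
\begin{equation}\label{tocircle}
\int_\T|S(u)|^2\,du\ll\bigl(\bx{G_1}_{s_0,L}\bigr)^{\eta_0}+N^{-\eta_0}.
\end{equation}

\subsection{From the circle to the integers}
It remains to bound $\bx{G_1}_{s_0,L}$ in terms of $\mathcal U$. Write $\Psi=\mathcal D_{s_0,L}G_1$. The substitution $v=b(x)$ gives
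\[
\bx{G_1}_{s_0,L}=\int_\T G_1\Psi=\int_{N^{c_1}}^{(4N)^{c_2}}f_1(\floor x)\Psi(b(x))\frac{dx}{x\log x}.
\]
We cut the range into $O(\log N)$ intervals $[X,X']$ with $X'\le2X$. For each of them put $H=X^\theta$ and $M=\lfloor X^{\theta'}\rfloor$, so that $M/X\le L$. Replacing $x$ by $x+m$ and averaging over $m\in[M]$, we see that the interval contributes
\begin{equation}\label{piece}
\ll\frac1{\log N}\Bigl(\frac1X\int_X^{2X}|A(x)|\,dx+\frac MX\Bigr),\qquad\text{where }A(x)=\E_mf_1(\floor x+m)\Psi(b(x+m)).
\end{equation}
Let $Z_x(m)$ be the Taylor polynomial of degree $\lceil B\rceil+1$ of $b(x+m)-b(x)$. For $m\in[M]$ we have $|Z_x(m)|\le L$, and~\eqref{lip} shows that
\[
\Psi(b(x+m))=\Psi(b(x)+Z_x(m))+O(1/N).
\]
By Lemma~\ref{lem_dual}, the main term agrees on $[M]$ with $4^{s_0}$ times a sequence of bounded level. Let $s\ge2$ be the integer which Lemma~\ref{lem_remove} associates with this level, and take $R=\floor{H/s}$. We get
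\[
|A(x)|^{2^s}\ll\abs{\E_m\E_{r_1,\ldots,r_s}\Delta_rf_1(\floor x+m)}+\frac RM+\frac1N .
\]
Write $r_j=y_j^1-y_j^0$ with $y^0,y^1\in[R]^s$, and shift $m$ by $y_1^0+\cdots+y_s^0$. Up to $O(R/M)$, the last average is
\[
\E_m\E_{y^1}\E_{y^0}\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}f_1\bigl(\floor x+m+y_1^{\epsilon_1}+\cdots+y_s^{\epsilon_s}\bigr).
\]
Fix $m$ and $y^1$. All arguments lie in $(x+m,x+m+H]$, and we embed this interval in a cyclic group of order between $4H$ and $5H$. Each factor with $\epsilon\ne0$, and each cutoff $1_{[R]}(y_j^0)$, is independent of at least one coordinate of $y^0$. So $s$ applications of the Cauchy--Schwarz inequality bound the average over $y^0$ by $O(\|f_1\|_{U^s(x+m,x+m+H]})$.

We now integrate over $x$. Since $N\le X\le N^{c_2+1}$, we obtain
\[
\frac1X\int_X^{2X}|A(x)|^{2^s}\,dx\ll\mathcal U+N^{-(\theta'-\theta)}.
\]
By H\"older's inequality and~\eqref{piece},
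\[
\bx{G_1}_{s_0,L}\ll\bigl(\mathcal U+N^{-(\theta'-\theta)}\bigr)^{1/2^s}.
\]
We insert this into~\eqref{tocircle}. As $dc=c\,du$, the Cauchy--Schwarz inequality completes the proof of Theorem~\ref{thm_control}. \qed

\end{document}
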